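\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}

\DeclareMathOperator{\divo}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbb M}
\newcommand{\TT}{\mathbb T^3}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\bu}{\mathbf u}\newcommand{\bv}{\mathbf v}
\newcommand{\bx}{\mathbf x}\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}\newcommand{\be}{\mathbf e}
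\newcommand{\bff}{\mathbf f}\newcommand{\bg}{\mathbf g}
\newcommand{\bn}{\mathbf n}\newcommand{\bo}{\mathbf o}
\newcommand{\bc}{\mathbf c}\newcommand{\bd}{\mathbf d}
\newcommand{\zero}{\mathbf 0}
\newcommand{\bA}{\mathbf A}\newcommand{\bD}{\mathbf D}
\newcommand{\bF}{\mathbf F}\newcommand{\bG}{\mathbf G}
\newc\bH
\newcommand{\bI}{\mathbf I}\newcommand{\bK}{\mathbf K}
\newcommand{\bL}{\mathbf L}\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}\newcommand{\bO}{\mathbf O}
\newcommand{\bP}{\mathbf P}\newcommand{\bQ}{\mathbf Q}
\newcommand{\bS}{\mathbf S}\newcommand{\bU}{\mathbf U}
\newcommand{\bX}{\mathbf X}\newcommand{\bZ}{\mathbf Z}
\newcommand{\bnu}{\bm\nu}\newcommand{\bxi}{\bm\xi}
\newcommand{\bet}{\bm\eta}\newcommand{\bpsi}{\bm\psi}
\newcommand{\bphi}{\bm\phi}\newcommand{\bPsi}{\bm\Psi}
\newcommand{\bSig}{\bm\Sigma}\newcommand{\bTh}{\bm\Theta}
\newcommand{\Du}{\mathbf{Du}}

\begin{document}

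\title{Unbounded velocity gradients in three-dimensional flows\\ with $(p,\delta)$-structure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $p\in(1,\infty)$ and $\delta\ge0$ we construct an extra stress tensor with $(p,\delta)$-structure for which the three-dimensional $p$-Stokes system with zero force has a weak solution whose gradient has a power singularity. Thus neither Lipschitz regularity nor the full Calder\'on--Zygmund theory holds in this class. For $\delta>0$ we also obtain smooth space-periodic solutions of the unforced $p$-Navier--Stokes system whose gradient blows up in finite time. The stress tensors are anisotropic, but they differ from the usual power law only on an arbitrarily thin cone of large strain rates.
\end{abstract}

\section{Introduction}

The subject of this paper is the interior regularity of flows of incompressible fluids with a nonlinear viscous stress. Steady slow motions of such a fluid in a bounded domain $\Omega\subset\R^3$ obey the $p$-Stokes system
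\begin{equation}\label{eq:stokes}
\begin{aligned}
-\divo\bS(\Du)+\nabla\pi&=\bff&&\text{in }\Omega,\\
\divo\bu&=0&&\text{in }\Omega,\\
\bu&=\zero&&\text{on }\partial\Omega,
\end{aligned}
\end{equation}
and unsteady motions obey the $p$-Navier--Stokes system
\begin{equation}\label{eq:ns}
\partial_t\bu+[\nabla\bu]\bu-\divo\bS(\Du)+\nabla\pi=\bff,\qquad\divo\bu=0.
\end{equation}
The unknowns are the velocity $\bu$ and the pressure $\pi$, the force $\bff$ is prescribed, and $\Du$ is the symmetric part of $\nabla\bu$. The model for the extra stress tensor $\bS$ is the power law
\begin{equation}\label{eq:power}
\bS_\delta(\bP):=(\delta^2+|\bP|^2)^{\frac{p-2}2}\bP,\qquad p\in(1,\infty),\ \delta\ge0.
\end{equation}
Much of the theory is developed for all tensors having the growth and the ellipticity of \eqref{eq:power}, the tensors with $(p,\delta)$-structure.

In this class, difference quotients show that $\bF(\Du):=(\delta+|\Du|)^{\frac{p-2}2}\Du$ belongs to $W^{1,2}_{\rm loc}$ (see \cite{FS,BR}, and \cite{KR} for a proof without the pressure). This gives $\nabla\bu\in L^{3p}_{\rm loc}$. For planar flows one can go on to the H\"older continuity of $\nabla\bu$ (see \cite{KMS97,KMS02,Shi,DKS}). In three dimensions one has partial regularity \cite{FS,Ser} and Calder\'on--Zygmund estimates in a bounded range of exponents \cite{DK}. For the power law without the constraint $\divo\bu=0$ and $p$ near $2$, see \cite{ISSV}. The unsteady periodic problem has global strong solutions if $p\ge\frac{11}5$ (see \cite{Lad,MNRR}). However, it has been an open question whether the velocity gradient of a three-dimensional flow with smooth data, steady or unsteady, can become unbounded while the velocity stays bounded (see, e.g., the discussion in \cite{Relax}).

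We show that it can, for every $p\in(1,\infty)$. Let $r=|\bx|$, let $\bA$ be a fixed diagonal trace-free matrix and let $\eps>0$ be small. For a suitable $\bS$ with $(p,\delta)$-structure, the field
\begin{equation}\label{eq:example}
\bu(\bx)=\curl\Big(r^{-\eps^2}\Big(\frac13\bA\bx+\frac\eps r\nabla(x_1x_2x_3)\Big)\times\bx\Big),\qquad|\Du|\sim r^{-\eps^2},
\end{equation}
solves the $p$-Stokes system with zero force near the origin (Theorem~\ref{thm:steady}). In particular, an upper bound on the exponent in the Calder\'on--Zygmund theory cannot be avoided. Moreover, such singularities form spontaneously. For $\delta>0$ there are a smooth $\bS$ with $(p,\delta)$-structure and a smooth periodic solution of \eqref{eq:ns} with $\bff=\zero$ whose gradient blows up in finite time (Theorem~\ref{thm:unsteady}). This includes Ladyzhenskaya's range $p\ge\frac52$, where weak solutions are global and unique.

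The strategy of prescribing a singular field first and building the equation afterwards goes back to Ne\v cas \cite{Nec}. For systems depending on the full gradient, \v Sver\'ak and Yan \cite{SY} found non-Lipschitz minimizers $\R^3\to\R^5$, and Mooney and Savin \cite{MS} found Lipschitz minimizers $\R^3\to\R^2$ which are not $C^1$. For blow-up in linear and quasilinear parabolic systems see \cite{SJ,Moo}. These constructions do not apply here, since the field has to be solenoidal and the stress sees only the five components of $\Du$. We start from an explicit family of flows generated by the cubic $x_1x_2x_3$, along which stress and strain rate are monotonically related (Theorem~\ref{thm:model}). We then let the strain rate drift to infinity in the direction of $\bA$, so that distinct points of space-time have distinct strain rates. Consequently, any small error in the momentum equation can be made part of the constitutive law, once it is written as the divergence of a symmetric tensor (Theorem~\ref{thm:div}). The last device is borrowed from convex integration (cf.~\cite{DLS}). The mechanism is purely viscous and is unrelated to the blow-up for the forced Navier--Stokes equations (see \cite{LR} and the references there).

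Our tensors are not isotropic, and we do not claim that they have a potential. For the power law \eqref{eq:power} itself the question remains open. They do, however, coincide with \eqref{eq:power} outside an arbitrarily thin cone of arbitrarily large strain rates, with characteristics depending only on $p$. Hence a gradient bound for \eqref{eq:power} cannot be obtained by any method which is stable under such changes of the law.

\section{Preliminaries}

\subsection{Notation}
The letter $C$ stands for constants whose value may vary, and $f\sim g$ means $C^{-1}f\le g\le Cf$. We write $r:=|\bx|$ and $\bnu:=\bx/r$, and $B_\mu$ is the open ball of radius $\mu$ about the origin. We fix a smooth function $\chi:\R\to[0,1]$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. The torus $\R^3/(2\pi\mathbb Z)^3$ is denoted by $\TT$.

The space of symmetric $3\times3$ matrices is denoted by $\M$. It carries the scalar product $\bP\cdot\bQ=\sum P_{ij}Q_{ij}$. We put $\bc\odot\bd:=\frac12(\bc\otimes\bd+\bd\otimes\bc)$, and a prime denotes the derivative of a map. Further,
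$$
h(\bx):=x_1x_2x_3,\qquad\bL(\bx):=\nabla^2h(\bx),\qquad\bo(\bP):=(P_{23},P_{13},P_{12})^\top.
$$
Thus $\bL(\bo(\bP))$ is the off-diagonal part of $\bP\in\M$, and
\begin{equation}\label{eq:Lo}
\bo(\bL(\bx))=\bx,\qquad|\bL(\bx)|=\sqrt2\,|\bx|,\qquad\sqrt2\,|\bo(\bP)|\le|\bP|.
\end{equation}
We repeatedly use the identity
\begin{equation}\label{eq:curl}
\curl(\bv\times\bx)=2\bv+[\nabla\bv]\bx\qquad\text{if }\divo\bv=0.
\end{equation}

Consider the group of the four matrices $\bO=\diag(\pm1,\pm1,\pm1)$ with $\det\bO=1$. A scalar, vector or tensor field is called \emph{equivariant} if
$$
q(\bO\bx)=q(\bx),\qquad\bv(\bO\bx)=\bO\bv(\bx),\qquad\bSig(\bO\bx)=\bO\bSig(\bx)\bO,
$$
respectively, for all these $\bO$. A map $\bS:\M\to\M$ is equivariant if $\bS(\bO\bP\bO)=\bO\bS(\bP)\bO$. The function $h$ is equivariant, and the only vector fixed by the group is $\zero$.

\subsection{$(p,\delta)$-structure}
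\begin{df}
Let $p\in(1,\infty)$ and $\delta\ge0$. A map $\bS\in C^0(\M,\M)\cap C^1(\M\setminus\{\zero\},\M)$ with $\bS(\zero)=\zero$ has \emph{$(p,\delta)$-structure} if there are $\gamma_0,\gamma_1>0$, the \emph{characteristics} of $\bS$, such that
$$
\bS'(\bP)\bQ\cdot\bQ\ge\gamma_0(\delta+|\bP|)^{p-2}|\bQ|^2,\qquad|\bS'(\bP)\bQ|\le\gamma_1(\delta+|\bP|)^{p-2}|\bQ|
$$
for all $\bP,\bQ\in\M$ with $\bP\ne\zero$.
\end{df}
Up to the values of the constants, this is the definition used in \cite{BR,KR}, where $\bS$ is extended to all matrices through their symmetric part. For such $\bS$ and smooth $\bff$, problem \eqref{eq:stokes} has exactly one weak solution $\bu\in W^{1,p}_0(\Omega)$.

We fix $\bA:=6^{-1/2}\diag(1,1,-2)$ and set
$$
\lambda(\bP):=\bP\cdot\bA,\qquad\beta(\bP):=\frac{|\bP-\lambda(\bP)\bA|}{\lambda(\bP)}\quad\text{if }\lambda(\bP)>0.
$$
For $\kappa,M>0$ we define the truncated cone $\cC(\kappa,M):=\{\bP\in\M\mid\lambda(\bP)>M,\ \beta(\bP)<\kappa\}$.

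\begin{df}
A map $\bS$ with $(p,\delta)$-structure is called \emph{$(\kappa,M)$-admissible} if $\bS-\bS_\delta$ belongs to $C^\infty(\M,\M)$ and vanishes outside $\cC(\kappa,M)$.
\end{df}
An admissible tensor is smooth on $\M$ if $\delta>0$, and smooth on $\M\setminus\{\zero\}$ if $\delta=0$.

\subsection{Smooth periodic solutions}
We need the following standard fact.

\begin{lem}\label{lem:local}
Let $\delta>0$ and let $\bS\in C^\infty(\M,\M)$ have $(p,\delta)$-structure. Consider a family of data consisting of $T>0$, a solenoidal $\bu_0\in C^\infty(\TT)$ and $\bff\in C^\infty(\TT\times[0,T])$, such that each derivative of $\bu_0$ and $\bff$ is bounded uniformly in the family. Then there is $T_0>0$ such that, whenever $T\le T_0$, system \eqref{eq:ns} has a unique smooth solution on $\TT\times[0,T]$ with $\bu(0)=\bu_0$. Each derivative of $\bu$ and $\nabla\pi$ is bounded uniformly in the family.
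\end{lem}
\begin{proof}
For a spatial derivative $\partial^k$ of order $k\ge1$, the Moser inequalities give
$$
\|\partial^k\bS(\Du)-\bS'(\Du)\partial^k\Du\|_2\le C_k(\|\bu\|_{C^2})\,\|\bu\|_{W^{k,2}}.
$$
By ellipticity and the inequalities of Korn and Young, the Fourier--Galerkin approximations therefore satisfy
$$
\frac{d}{dt}\|\bu\|_{W^{k,2}}^2\le C_k(\|\bu\|_{C^2})\,\|\bu\|_{W^{k,2}}^2+\|\bff\|^2_{W^{k,2}}.
$$
For $k=4$ this yields $T_0$ and a bound in $C^2$. The inequality is then linear for all higher $k$, and the time derivatives and $\nabla\pi$ are read off from the equation. The difference $\bv$ of two solutions satisfies $\frac d{dt}\|\bv\|_2^2\le2\|\nabla\bu\|_\infty\|\bv\|_2^2$ by monotonicity, which gives uniqueness.
\end{proof}

\section{A family of model flows}

Our flows depend on a parameter $\tau$, which will be the time remaining until blow-up. Given $\sigma\in(0,\frac12]$ and $\iota>0$, let
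$$
\cD:=\{(\bx,\tau)\in\R^4\setminus\{0\}\mid\tau\ge-\iota r^\sigma\}.
$$
A field $g$ on $\cD$ is \emph{homogeneous of degree $d$} if $g(\mu\bx,\mu^\sigma\tau)=\mu^dg(\bx,\tau)$ for all $\mu>0$. The equation $r^2R^{-2}+\tau^2R^{-2\sigma}=1$ defines a smooth positive function $R$ on $\cD$ which is homogeneous of degree $1$. It satisfies $R\ge r$, $R\sim r+|\tau|^{1/\sigma}$ and $R(\bx,0)=r$. The operators $\nabla$, $\bD$, $\divo$ and $\curl$ act on $\bx$ only.

\begin{thm}\label{thm:model}
There exist $\sigma$, $\iota$, a closed ball $B\subset\R^3$ about the origin of radius greater than $3$, an equivariant map $\bH\in C^\infty(B,\M)$, and smooth equivariant fields $\bpsi,\bz,q$ on $\cD$, homogeneous of degrees $2,0,0$, with the following properties:
\begin{itemize}
\item[\rm(i)] The map $(\bz,\log R)$ is a diffeomorphism of $\cD$ onto $B\times\R$, and $|\bz|\le3$ if $\tau\ge0$.
\item[\rm(ii)] $\bD\curl\bpsi=\bL(\bz)-\bH(\bz)$ and $\divo\big(\bL(\bz)+\bH(\bz)\big)=\nabla q$ in $\cD$.
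\item[\rm(iii)] $|\bH'(\by)\bet|\le\frac9{10}|\bL(\bet)|$ for all $\by\in B$ and $\bet\in\R^3$.
\item[\rm(iv)] $\bpsi(\bx,0)=r^{-1}\nabla h(\bx)\times\bx$.
\end{itemize}
\end{thm}

Properties (ii) and (iii) say that half the difference of stress and strain rate is a strict contraction of half their sum. This is Minty's form of strong monotonicity \cite{Min}. Before proving the theorem we establish two lemmas. They involve the following maps, which are positively homogeneous of degree one:
$$
\bN(\by):=\frac{h(\by)}{|\by|^4}\big(3\,\by\otimes\by-|\by|^2\bI\big),\qquad
\bZ(\by):=\by\odot\Big(\frac{\nabla h(\by)}{|\by|^2}-\frac{3h(\by)}{|\by|^4}\,\by\Big).
$$
We write $\vt:=r\,\frac d{dr}$.

\begin{lem}\label{lem:ident}
For $w\in C^\infty(0,\infty)$ define $\bpsi:=r^{-1}w(r)\,\nabla h(\bx)\times\bx$, $m:=(\vt-1)(\vt+6)w$ and
\begin{equation}\label{eq:rhoH}
\begin{aligned}
\rho&:=\tfrac18(\vt+4)(\vt+6)w,\\
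\bH&:=\tfrac18\vt(\vt+2)w\;\bL(\bnu)+3(1-\vt)w\;\bN(\bnu)+\vt(1-\vt)w\;\bZ(\bnu).
\end{aligned}
\end{equation}
Then, for $\bx\ne\zero$,
$$
\bD\curl\bpsi=\rho\,\bL(\bnu)-\bH,\qquad\divo\big(\rho\,\bL(\bnu)+\bH\big)=\nabla\big(\tfrac32\,m\,h(\bnu)\big).
$$
\end{lem}
\begin{proof}
By \eqref{eq:curl} and $\nabla h\cdot\bx=3h$,
\begin{equation}\label{eq:U}
\bU:=\curl\bpsi=(\vt+3)w\,\frac{\nabla h(\bx)}r+3(1-\vt)w\,\frac{h(\bx)\,\bx}{r^3}.
\end{equation}
Denote the two coefficients by $w_1:=(\vt+3)w$ and $w_2:=3(1-\vt)w$. Then
$$
\bD\bU=w_1\bL(\bnu)+\big((\vt-1)w_1+w_2\big)\,\bnu\odot\nabla h(\bnu)+w_2\,h(\bnu)\bI+(\vt-3)w_2\,h(\bnu)\,\bnu\otimes\bnu.
$$
Since $(\vt-1)w_1+w_2=\vt(\vt-1)w$ and $\vt w_2=-3\vt(\vt-1)w$, this equals
$$
w_1\bL(\bnu)-w_2\bN(\bnu)-\vt(1-\vt)w\,\bZ(\bnu).
$$
As $\rho-w_1=\frac18\vt(\vt+2)w$, the first identity follows.

The components of $\nabla h\times\bx$ are harmonic cubics. For a harmonic cubic $k$ and a radial function $f$ one has $\Delta(fk)=r^{-2}k\,\vt(\vt+7)f$. Hence $\Delta\bpsi=r^{-3}m\,\nabla h\times\bx$, and \eqref{eq:U} with $r^{-2}m$ in place of $w$ gives
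$$
\divo\bD\bU=\tfrac12\Delta\bU=\tfrac12(\vt+1)m\,\frac{\nabla h}{r^3}+\tfrac32(3-\vt)m\,\frac{h\,\bx}{r^5}.
$$
On the other hand, $\Delta h=0$ and $\bL(\bx)\bx=2\nabla h$ imply
$$
\divo\big(2\rho\,\bL(\bnu)\big)=4(\vt-1)\rho\,\frac{\nabla h}{r^3}=\tfrac12(\vt+4)m\,\frac{\nabla h}{r^3}.
$$
Therefore $\rho\,\bL(\bnu)+\bH=2\rho\,\bL(\bnu)-\bD\bU$ has the divergence
\[
\tfrac32\Big(m\,\frac{\nabla h}{r^3}+(\vt-3)m\,\frac{h\,\bx}{r^5}\Big)=\tfrac32\nabla\Big(\frac{m\,h}{r^3}\Big).\qedhere
\]
\end{proof}

\begin{lem}\label{lem:lip}
For all $\by\ne\zero$ and $\bet\in\R^3$ we have $|\bN'(\by)\bet|\le\frac78|\bL(\bet)|$ and $|\bZ'(\by)\bet|\le3|\bL(\bet)|$.
\end{lem}
\begin{proof}
Let $|\by|=1$ and write $\bet=\eta_0\by+\eta_1\be$ with a unit vector $\be\perp\by$. Put $h_0:=h(\by)$, $\bc:=\nabla h(\by)-3h_0\by$ and $h_1:=\bc\cdot\be$. The trace-free matrix $\bL(\by)$ satisfies $\by\cdot\bL(\by)\by=6h_0$ and $\be\cdot\bL(\by)\by=2h_1$. Therefore
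\begin{equation}\label{eq:h01}
54h_0^2+8h_1^2\le|\bL(\by)|^2=2.
\end{equation}
We have
$$
\bN'(\by)\bet=(\eta_0h_0+\eta_1h_1)(3\,\by\otimes\by-\bI)+6\eta_1h_0\,\by\odot\be,
$$
and the two terms are orthogonal. Thus
$$
|\bN'(\by)\bet|^2=6(\eta_0h_0+\eta_1h_1)^2+18\eta_1^2h_0^2\le(24h_0^2+6h_1^2)|\bet|^2\le\tfrac32|\bet|^2=\tfrac34|\bL(\bet)|^2,
$$
and $\frac34<(\frac78)^2$. Next, \eqref{eq:h01} holds for every $\be\perp\by$, so $|\bc|\le\frac12$ and $|h_0|\le\frac15$. Hence
$$
\bZ'(\by)\bet=\bet\odot\bc+\eta_1\,\by\odot\big(\bL(\by)\be-3h_1\by-3h_0\be\big)
$$
has norm at most $(\frac12+\sqrt2+\frac32+\frac35)|\bet|\le3\sqrt2\,|\bet|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:model}]
Fix a smooth function $\alpha_0:(0,\infty)\to(0,1]$ with $\alpha_0(s)=1$ for $s\le1$ and $\alpha_0(s)=1/s$ for $s\ge2$. Put
$$
\alpha(r):=\alpha_0(r^\sigma),\qquad w(r):=\exp\Big(-\int_r^\infty\alpha(s)\,\frac{ds}s\Big).
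$$
Then $w$ is linear for $r\le1$, and $w=\exp(-r^{-\sigma}/\sigma)$ for $r^\sigma\ge2$. Moreover, $\vt w=\alpha w$ and $|\vt\alpha|+|\vt^2\alpha|\le C\sigma\alpha$ with $C$ independent of $\sigma$. It follows that $\vt^kw=\alpha w(\alpha^{k-1}+O(\sigma))$ for $k=1,2,3$. Consequently, for each polynomial $\mathfrak p(\vt)$ occurring in \eqref{eq:rhoH},
\begin{equation}\label{eq:adiab}
\mathfrak p(\vt)w=w\big(\mathfrak p(\alpha)+O(\sigma)\big),\qquad\vt\,\mathfrak p(\vt)w=\alpha w\big(\mathfrak p(\alpha)+O(\sigma)\big).
\end{equation}
For small $\sigma$ the function $\rho$ thus increases from $0$ to $3$ and has a positive derivative. Hence $\bz:=\rho\bnu$ is a diffeomorphism of $\R^3$ onto $B_3$, and we may regard $\bH$ as a function of $\bz$. Near the origin $\bz$ and $\bH$ are linear, $\bpsi$ is a polynomial and $m=0$.

Let $\bxi=\xi_0\bnu+\bxi_1$ with $\bxi_1\perp\bnu$, and put $\bet:=\alpha\xi_0\bnu+\bxi_1$. Let $\bX$ be one of the maps $\bL$, $\bN$, $\bZ$ or the identity. Then $\bX'(\bnu)\bnu=\bX(\bnu)$, so \eqref{eq:adiab} gives
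$$
r\,\partial_{\bxi}\big(\mathfrak p(\vt)w\;\bX(\bnu)\big)=w\big(\mathfrak p(\alpha)\,\bX'(\bnu)\bet+O(\sigma)|\bet|\big).
$$
With Lemma~\ref{lem:lip} we obtain, for $\bxi\ne\zero$,
\begin{equation}\label{eq:ratio}
\frac{|\partial_{\bxi}\bH|}{|\bL(\partial_{\bxi}\bz)|}\le\frac{|\alpha(\alpha+2)|+21|1-\alpha|+24|\alpha(1-\alpha)|}{(\alpha+4)(\alpha+6)}+O(\sigma).
\end{equation}
For $\alpha\in[0,1]$ the fraction on the right equals $(21+5\alpha-23\alpha^2)/(24+10\alpha+\alpha^2)$, which is at most $\frac78$. We fix $\sigma$ so small that the right-hand side of \eqref{eq:ratio} is at most $\frac89$.

For $\tau>0$ we now apply Lemma~\ref{lem:ident} to the profile $r\mapsto w(r\tau^{-1/\sigma})$. This defines $\bpsi$, $\bz=\rho\bnu$, $\bH$ and $q=\frac32mh(\bnu)$ with the stated homogeneities, and $\bH$ is the same function of $\bz$ for all $\tau>0$. For $r^\sigma\ge2\tau$ the profile equals $\exp(-\zeta/\sigma)$, where $\zeta:=\tau r^{-\sigma}$. We use this formula also for $\tau\le0$. Then all fields are smooth in $\cD$, and (iv) holds. Near $\zeta=0$ the function $\rho$ is a smooth function of $\zeta$, namely
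$$
\rho=3-\frac{(4-\sigma)(6-\sigma)}{8\sigma}\,\zeta+O(\zeta^2).
$$
For small $\iota$, the map $\bz$ is therefore a diffeomorphism of $\cD\cap\{R=1\}$ onto a closed ball $B$ of radius greater than $3$. This proves (i), and it shows that $\bH$ is a smooth function of $\bz\in B$. Property (ii) follows from Lemma~\ref{lem:ident}. Finally, (iii) holds on $\overline{B_3}$ with the constant $\frac89$, and hence on $B$ with the constant $\frac9{10}$ if $\iota$ is small enough.
\end{proof}

\begin{rem}\label{rem:explicit}
For $p=2$ the two lemmas already give a steady example with an explicit exponent. Take $w=r^\alpha$ with $\alpha=-\frac1{20}$. Then \eqref{eq:ratio} holds without the error term, and the fraction equals $23.4075/23.5025<1$. So $\bH$ is a positively homogeneous function of $\bz\in\R^3$ which satisfies (iii) with a constant below $1$. Multiplication by a slowly varying cut-off function of $\log|\bz|$ preserves this bound and makes $\bH$ vanish near $\bz=\zero$. The relation
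$$
\bS\big(\bX-\bH(\bo(\bX))\big):=\bX+\bH(\bo(\bX)),\qquad\bX\in\M,
$$
then defines a smooth $\bS$ with $(2,\delta)$-structure. By \eqref{eq:U}, the field $59\,r^{-21/20}\nabla h+63\,r^{-61/20}h\,\bx$ solves the corresponding Stokes system with zero force near the origin. Its gradient is not in $L^{60}$.
\end{rem}

From now on the objects of Theorem~\ref{thm:model} are fixed.

\section{Divergence equation}

We need a symmetric solution of $\divo\bSig=\bg$ which respects the scaling of $\cD$. For a smooth field $g$ on $\cD$ we put
$$
\|g\|_{k;d}:=\sum_{j=0}^k\ \sup_{\cD}\,R^{j-d}\big(|\nabla^jg|+R^\sigma|\nabla^j\partial_\tau g|\big).
$$
This is finite if $g$ is homogeneous of degree $d$. By Theorem~\ref{thm:model}(i) and scaling, the $C^1$-norm of $R^{-d}g$, considered as a function of $(\bz,\log R)\in B\times\R$, is at most $C\|g\|_{1;d}$.

\begin{thm}\label{thm:div}
There is a linear operator $\cG$, mapping smooth equivariant vector fields on $\cD$ to smooth equivariant $\M$-valued fields on $\cD$, with the following properties:
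\begin{itemize}
\item[\rm(i)] $\divo\cG\bg=\bg$.
\item[\rm(ii)] $\|\cG\bg\|_{1;d+1}\le C\|\bg\|_{3;d}$ for all $|d|\le2$.
\item[\rm(iii)] If $\bg$ is homogeneous of degree $d$, then $\cG\bg$ is homogeneous of degree $d+1$.
\end{itemize}
\end{thm}

Away from $\bx=\zero$ the equation can be solved on each sphere separately.

\begin{lem}\label{lem:sphere}
There is a linear operator $\cG_0$, mapping smooth equivariant vector fields on $\R^3\setminus\{\zero\}$ to smooth equivariant $\M$-valued fields, such that $\divo\cG_0\bg=\bg$ and, for every $\mu>0$,
$$
\max_{r=\mu}\big(|\cG_0\bg|+\mu|\nabla\cG_0\bg|\big)\le C\sum_{j=0}^3\mu^{j+1}\max_{r=\mu}|\nabla^j\bg|.
$$
It preserves smooth dependence on parameters and raises the degree of homogeneity by one. If $\bg$ vanishes on the sphere $\{r=\mu\}$, then so does $\cG_0\bg$.
\end{lem}
\begin{proof}
Let $\nabla_S$ and $\divo_S$ be the intrinsic operators of the unit sphere. If $\bM$ is an $\M$-valued field with $\bM\bnu=\zero$, then $\divo(r\bM)$ at the point $\mu\bnu$ depends only on $\bM_\mu:=\bM(\mu\,\cdot)$ restricted to the unit sphere. It equals
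$$
\divo_S\bM_\mu-(\operatorname{tr}\bM_\mu)\,\bnu.
$$
Write $\bg(\mu\bnu)=-2\phi\,\bnu+\bg_1$ with $\bg_1$ tangential. We look for $\bM_\mu=\phi\,(\bI-\bnu\otimes\bnu)+\bK\bX$, where $\bK\bX$ is the trace-free symmetric covariant derivative of a tangential vector field $\bX$. The equation becomes
$$
\divo_S\bK\bX=\bg_1-\nabla_S\phi.
$$
The operator on the left is elliptic and self-adjoint. Its kernel consists of the conformal Killing fields $\bc-(\bc\cdot\bnu)\bnu+\bd\times\bnu$ with $\bc,\bd\in\R^3$. The right-hand side $\bg_2$ is equivariant, so the vectors $\int\bg_2\,dS$ and $\int\bnu\times\bg_2\,dS$ are fixed by the group and vanish. Thus $\bg_2$ is orthogonal to the kernel, and there is a unique solution $\bX$ orthogonal to the kernel. It is equivariant, and Schauder's estimates give $\|\bM_\mu\|_{C^{k+1}}\le C_k\|\bg(\mu\,\cdot)\|_{C^{k+2}}$ on the unit sphere for all $k\ge0$. We put $\cG_0\bg:=r\bM$. The linear map $\bg(\mu\,\cdot)\mapsto\bM_\mu$ does not depend on $\mu$, so it commutes with derivatives with respect to $\mu$ and to parameters. All assertions follow.
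\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:div}]
Let $\chi_1:=\chi(r^\sigma/\tau)$ for $\tau>0$ and $\chi_1:=0$ for $\tau\le0$. This function is smooth on $\cD$ and homogeneous of degree $0$. For $\tau>0$ let $\bM$ be the diagonal matrix whose entry $M_{ii}$ is the primitive of $g_i$ with respect to $x_i$ which vanishes for $x_i=0$. Then $\bM$ is smooth and equivariant, and $\divo\bM=\bg$. On the support of $\chi_1$ we have $R\sim\tau^{1/\sigma}$ along the segments of integration, whence $\|\chi_1\bM\|_{3;d+1}\le C\|\bg\|_{3;d}$. The field
$$
\bg_0:=\bg-\divo(\chi_1\bM)=(1-\chi_1)\bg-\bM\nabla\chi_1
$$
vanishes for $r^\sigma\le\tau$, and $\|\bg_0\|_{3;d}\le C\|\bg\|_{3;d}$. Since $r\sim R$ on its support, Lemma~\ref{lem:sphere}, applied for each $\tau$, shows that $\cG\bg:=\chi_1\bM+\cG_0\bg_0$ has the required properties.
\end{proof}

\section{Construction of the stress tensor}\label{sec:law}

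Let $p\in(1,\infty)$, $\delta\ge0$ and $\kappa,M>0$ be given. We may decrease $\kappa$ and increase $M$ whenever this is convenient. For $\eps>0$ we put $a:=\eps^2$ and $b:=(p-1)a$, and we define on $\cD$
\begin{equation}\label{eq:u}
\bPsi:=R^{-a}\big(\tfrac13\bA\bx\times\bx+\eps\bpsi\big),\qquad\bu:=\curl\bPsi,\qquad\pi:=(p-1)\,\eps R^{-b}q.
\end{equation}
These fields are smooth, equivariant and homogeneous of degrees $2-a$, $1-a$ and $-b$. We always assume that $ap<1$ and $6a<\sigma$.

\begin{thm}\label{thm:law}
Let $\theta_1,\theta_2\in\{0,1\}$ and let $\eps$ be sufficiently small. Then
\begin{equation}\label{eq:size}
\tfrac34R^{-a}\le\lambda(\Du)\le|\Du|\le\tfrac32R^{-a}\qquad\text{in }\cD,
\end{equation}
and there are $R_0>0$ and an equivariant $(\kappa,M)$-admissible tensor $\bS$ such that
\begin{equation}\label{eq:localeq}
-\theta_1\partial_\tau\bu+\theta_2[\nabla\bu]\bu-\divo\bS(\Du)+\nabla\pi=\zero\qquad\text{in }\cD\cap\{\tau\ge0,\ R<R_0\}.
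\end{equation}
The characteristics of $\bS$ depend only on $p$. Moreover, for every $k$,
\begin{equation}\label{eq:symbol}
|\bS^{(k)}(\bP)|\le C_k|\bP|^{p-1}\qquad\text{if }|\bP|\ge1.
\end{equation}
\end{thm}

We first treat the case without inertia. Then we show that small additional stresses can be built into the law.

\begin{prop}\label{prop:stokes}
Theorem~\ref{thm:law} holds for $\theta_1=\theta_2=0$.
\end{prop}
\begin{proof}
In Step~1, the symbol $O(\eps^k)$ denotes a smooth function of $\bz\in B$ whose $C^1$-norm is at most $C\eps^k$. All constants $C$ in Steps~1--3 depend only on $p$.

\emph{Step 1: the stress field.} Every derivative falling on $R^{-a}$ or $R^{-b}$ produces a factor of order $\eps^2$. Hence \eqref{eq:curl} and Theorem~\ref{thm:model}(ii) give
\begin{equation}\label{eq:Du}
\Du=R^{-a}\big(\bA+\eps(\bL(\bz)-\bH(\bz))+O(\eps^2)\big),
\end{equation}
which implies \eqref{eq:size} and $\beta(\Du)\le C\eps$. For the same reason, if
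$$
\bSig_0:=R^{-b}\big(\bA+(p-1)\eps(\bL(\bz)+\bH(\bz))\big),
$$
then $\bg:=\nabla\pi-\divo\bSig_0$ is homogeneous of degree $-b-1$, and $\|\bg\|_{3;-b-1}\le C\eps^2$. By Theorem~\ref{thm:div}, the field $\bSig:=\bSig_0+\cG\bg$ satisfies
$$
\divo\bSig=\nabla\pi,\qquad\bSig=\bSig_0+R^{-b}O(\eps^2).
$$
On the half-space $\{\lambda>0\}$ we define
$$
\bS_*(\bP):=\lambda^{p-1}\bA+(p-1)\lambda^{p-2}(\bP-\lambda\bA),\qquad\lambda=\lambda(\bP).
$$
This map is positively homogeneous of degree $p-1$, with $\bS_*(\bA)=\bA$ and $\bS_*'(\bA)=(p-1)\,\mathrm{id}$. By \eqref{eq:Du},
$$
\bS_*(\Du)=R^{-b}\big(\bA+(p-1)\eps(\bL(\bz)-\bH(\bz))+O(\eps^2)\big).
$$
Since $\bo(\bA)=\zero$, we can therefore write
\begin{equation}\label{eq:graph}
\bSig=\bS_*(\Du)+2(p-1)\eps\,\lambda(\Du)^{p-1}\bH_\eps(\bz),\qquad\frac{\bo(\Du)}{\eps\,\lambda(\Du)}=\bz-\bn_\eps(\bz),
\end{equation}
where $\bH_\eps=\bH+O(\eps)$ and $\bn_\eps=\bo(\bH)+O(\eps)$.

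\emph{Step 2: a homogeneous law near the ray through $\bA$.} Fix a smooth radial map $\Pi:\R^3\to B$ with Lipschitz constant $1$ which is the identity on $\overline{B_3}$. By \eqref{eq:Lo} and Theorem~\ref{thm:model}(iii), the Lipschitz constant of $\bn_\eps\circ\Pi$ is at most $\frac9{10}+C\eps\le\frac{19}{20}$. Hence
$$
\Gamma(\by):=\by-\bn_\eps(\Pi\by)
$$
is a diffeomorphism of $\R^3$, and its inverse has Lipschitz constant at most $20$. For $\lambda=\lambda(\bP)>0$ we define
$$
\by(\bP):=\Gamma^{-1}\Big(\frac{\bo(\bP)}{\eps\lambda}\Big),\qquad\bS_1(\bP):=\bS_*(\bP)+2(p-1)\eps\,\lambda^{p-1}\bH_\eps\big(\Pi\by(\bP)\big).
$$
The map $\bS_1$ is smooth, equivariant and positively homogeneous of degree $p-1$. If $\tau\ge0$, then $|\bz|\le3$, so \eqref{eq:graph} gives $\by(\Du)=\bz$ and $\bS_1(\Du)=\bSig$.

We claim that, for $\eps\le\kappa$ and $\kappa$ small,
\begin{equation}\label{eq:S1}
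\bS_1'(\bP)\bQ\cdot\bQ\ge\frac{p-1}{20}\,\lambda^{p-2}|\bQ|^2,\qquad|\bS_1'(\bP)|\le C\lambda^{p-2}\qquad\text{if }\beta(\bP)\le\kappa.
\end{equation}
By homogeneity we may assume that $\lambda(\bP)=1$ and $|\bQ|=1$. Put
$$
\bet:=\eps\,\by'(\bP)\bQ,\qquad\bK:=(\bH\circ\Pi)'(\by(\bP))\,\bet.
$$
Differentiating the definition of $\by$, we find $\Gamma'\bet=\bo(\bQ)-\lambda(\bQ)\,\bo(\bP)$, where $|\bo(\bP)|\le\kappa$. Thus $|\bet|\le C$ and $|\bet-\bo(\bQ+\bK)|\le C\kappa$. By Theorem~\ref{thm:model}(iii) and \eqref{eq:Lo},
$$
|\bK|\le\tfrac9{10}\sqrt2\,|\bet|\le\tfrac9{10}|\bQ+\bK|+C\kappa.
$$
Consequently,
$$
(\bQ+2\bK)\cdot\bQ=|\bQ+\bK|^2-|\bK|^2\ge\tfrac1{19}\big(|\bQ+\bK|+|\bK|\big)^2-C\kappa\ge\tfrac1{19}-C\kappa.
$$
Since $|\bS_1'(\bP)\bQ-(p-1)(\bQ+2\bK)|\le C\kappa$, the claim follows.

\emph{Step 3: transition to the power law.} Choose $\kappa_1\in(0,\kappa)$ and a smooth function $\eta:\R\to[0,1]$ such that
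$$
\eta=1\text{ on }(-\infty,\kappa_1],\qquad\eta=0\text{ on }[\kappa,\infty),\qquad|s\,\eta'(s)|\le\kappa.
$$
This is possible if $\log(\kappa/\kappa_1)$ is large. Let $\eps\le\kappa_1$ be so small that $\beta(\Du)\le\frac12\kappa_1$ in $\cD$, and let $M\ge1$ be so large that $\delta^2\le\kappa_1M^2$. Put
$$
\omega(\bP):=\eta(\beta(\bP))\big(1-\chi(\lambda(\bP)/M)\big),\qquad\bS:=\bS_\delta+\omega\,(\bS_1-\bS_\delta),
$$
where $\omega$ is extended by zero to $\{\lambda\le0\}$. In $\cC(\kappa,M)$ we have $\lambda\sim\delta+|\bP|$ and
$$
|\bS_1-\bS_\delta|\le C\lambda^{p-1}(\beta+\eps+\delta^2\lambda^{-2})\le C\lambda^{p-1}(\beta+\kappa_1).
$$
Since $\beta\ge\kappa_1$ wherever $\eta'(\beta)\ne0$, it follows that $|\nabla\omega|\,|\bS_1-\bS_\delta|\le C\kappa\lambda^{p-2}$. Hence
$$
\big|\bS'-(1-\omega)\bS_\delta'-\omega\bS_1'\big|\le C\kappa\lambda^{p-2}.
$$
By \eqref{eq:S1}, for small $\kappa$ the tensor $\bS$ has $(p,\delta)$-structure with characteristics depending only on $p$. It is admissible and equivariant, and \eqref{eq:symbol} follows from the homogeneity of $\bS_1$ and $\beta$. For small $R$ we have $\omega(\Du)=1$. If in addition $\tau\ge0$, then $\bS(\Du)=\bSig$, which proves \eqref{eq:localeq}.
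\end{proof}

In the rest of the paper $\eps$ is fixed, and constants may depend on it.

\begin{lem}\label{lem:correct}
There are $c_0,C>0$ with the following property. Let $\bP_1,\bSig_1$ be smooth $\M$-valued fields on $\cD$ such that $\|\bP_1\|_{1;-a}\le c_0$, $\|\bSig_1\|_{1;-b}<\infty$, and $\bSig_1=\zero$ for $R\ge R_1$. Then there is $\widehat\bS\in C^\infty(\M,\M)$ such that:
\begin{itemize}
\item[\rm(i)] $\widehat\bS(\Du+\bP_1)=\bSig_1$ in $\cD\cap\{\tau\ge0\}$.
\item[\rm(ii)] $\widehat\bS$ vanishes outside $\cC(\kappa,\frac12R_1^{-a})$.
\item[\rm(iii)] $|\widehat\bS'(\bP)|\le C\|\bSig_1\|_{1;-b}\,|\bP|^{p-2}$.
\end{itemize}
\end{lem}
\begin{proof}
We use $(\bz,s)\in B\times\R$, where $s:=\log R$, as coordinates on $\cD$. For small $c_0$, the field $\widetilde\bP:=\Du+\bP_1$ satisfies $\frac12<R^a\lambda(\widetilde\bP)<2$ and $\beta(\widetilde\bP)\le\kappa_1$. On $\{\lambda>0\}$ define
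$$
\Lambda(\bP):=\Big(\frac{\bo(\bP)}{\eps\,\lambda(\bP)},\ -\frac1a\log\lambda(\bP)\Big)\in\R^3\times\R.
$$
By \eqref{eq:Du} and \eqref{eq:graph},
$$
\Lambda(\widetilde\bP(\bz,s))=\big(\bz-\bn_\eps(\bz),\ s+\ell(\bz)\big)+\Phi_1(\bz,s),
$$
where $\ell\in C^\infty(B)$ does not depend on $\bP_1$, and $\|\Phi_1\|_{C^1}\le Cc_0$. The map $(\by,s)\mapsto(\Gamma(\by),s+\ell(\Pi\by))$ is a diffeomorphism of $\R^4$ with Lipschitz inverse. For small $c_0$ the same is true, with a uniform constant, of
$$
\Phi(\by,s):=\big(\Gamma(\by),\ s+\ell(\Pi\by)\big)+\Phi_1(\Pi\by,s).
$$
The field $\bTh:=\lambda(\widetilde\bP)^{1-p}\bSig_1$ satisfies $\|\bTh\|_{C^1(B\times\R)}\le C\|\bSig_1\|_{1;-b}$. For $\lambda(\bP)>0$ we set
\begin{equation}\label{eq:Shat}
\widehat\bS(\bP):=\eta(\beta(\bP))\,\lambda(\bP)^{p-1}\,\bTh(\Pi\by,s),\qquad(\by,s):=\Phi^{-1}(\Lambda(\bP)).
\end{equation}
For $|\bz|\le3$ we have $\Phi(\bz,s)=\Lambda(\widetilde\bP(\bz,s))$, which gives (i). Comparing the last components of $\Phi(\by,s)$ and $\Lambda(\bP)$, we see that $\lambda(\bP)=\lambda(\widetilde\bP(\Pi\by,s))>\frac12e^{-as}$. If $\widehat\bS(\bP)\ne\zero$, then $e^s<R_1$. So (ii) holds, and $\widehat\bS$ extends smoothly by zero to $\M$. Finally, $|\Lambda'(\bP)|\le C|\bP|^{-1}$ for $\beta(\bP)\le\kappa$, which implies (iii).
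\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:law}]
Let $\bS$ be the tensor from Proposition~\ref{prop:stokes}. The field $\bg:=-\theta_1\partial_\tau\bu+\theta_2[\nabla\bu]\bu$ is equivariant. It is the sum of two homogeneous terms of the nonnegative degrees $1-a-\sigma$ and $1-2a$. By Theorem~\ref{thm:div}, for $R_1\le1$ the field $\bSig_1:=\chi(2R/R_1)\,\cG\bg$ satisfies $\|\bSig_1\|_{1;-b}\le CR_1$. We apply Lemma~\ref{lem:correct} with $\bP_1=\zero$.

If $R_1$ is small, then $\bS+\widehat\bS$ is admissible with the characteristics $\frac12\gamma_0$ and $2\gamma_1$. It satisfies \eqref{eq:localeq} for small $R$, because $\divo\widehat\bS(\Du)=\bg$ there. It is equivariant, since all ingredients of \eqref{eq:Shat} are. As $\bP_1=\zero$, the map $\Phi$ commutes with translations in $s$. Hence, for large $|\bP|$, the map $\widehat\bS$ is a sum of two smooth homogeneous maps of degree less than $p-1$. This gives \eqref{eq:symbol}.
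\end{proof}

\section{Interior singularities}

We begin with steady flows.

\begin{thm}\label{thm:steady}
Let $p\in(1,\infty)$, $\delta\ge0$ and $\kappa,M>0$. Then there exist $a>0$ and a $(\kappa,M)$-admissible tensor $\bS$, with characteristics depending only on $p$, such that the following holds:
\begin{itemize}
\item[\rm(i)] The field \eqref{eq:example}, with $\eps^2=a$, is a weak solution of $-\divo\bS(\Du)+\nabla\pi=\zero$, $\divo\bu=0$ in a ball about the origin. It satisfies $|\Du|\sim r^{-a}$, so that $\Du\notin L^{3/a}_{\rm loc}$.
\item[\rm(ii)] If $\delta>0$ and $\Omega\subset\R^3$ is a bounded domain, then there is $\bff\in C_0^\infty(\Omega)$ such that the unique weak solution of \eqref{eq:stokes} satisfies $\Du\notin L^{3/a}_{\rm loc}(\Omega)$.
\end{itemize}
With a different $\bS$, the same fields are singular weak solutions of the steady system with the convective term $[\nabla\bu]\bu$.
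\end{thm}

\begin{cor}
In three dimensions, the $(p,\delta)$-structure of $\bS$ does not imply that solutions of $-\divo\bS(\Du)+\nabla\pi=\divo\bG$, $\divo\bu=0$ satisfy
$$
\bG\in L^{sp/(p-1)}_{\rm loc}\ \Longrightarrow\ \nabla\bu\in L^{sp}_{\rm loc}\qquad\text{for all }s\in[1,\infty).
$$
Nor does it imply $\bF(\Du)\in W^{1,3}_{\rm loc}$. Both statements fail already for $\bG=\zero$.
\end{cor}

The corollary follows from Theorem~\ref{thm:steady}(i), since $W^{1,3}_{\rm loc}\subset L^s_{\rm loc}$ for all finite $s$.

\begin{proof}[Proof of Theorem \ref{thm:steady}]
We use Theorem~\ref{thm:law} with $\theta_1=0$ and restrict all fields to $\tau=0$. By Theorem~\ref{thm:model}(iv), the velocity \eqref{eq:u} then coincides with \eqref{eq:example}. It is homogeneous of degree $1-a$, and it belongs to $W^{1,p}_{\rm loc}$ because $ap<1$. The equation holds classically for $0<r<R_0$, and there $|\bS(\Du)|+|\pi|+|\bu|^2\le Cr^{-b}$ with $b<1$. Multiplying a test function by $1-\chi(r/\mu)$ therefore causes an error of order $\mu^{2-b}$. Letting $\mu\to0$, we obtain the equation in $B_{R_0}$. This proves (i).

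For (ii) we may assume that $\zero\in\Omega$. Choose $\mu<R_0/2$ with $\overline{B_{2\mu}}\subset\Omega$, and replace $\bu$ and $\pi$ by $\curl(\chi(r/\mu)\bPsi)$ and $\chi(r/\mu)\pi$. Define $\bff$ by the equation. Then $\bff$ vanishes in $B_\mu$ and outside $B_{2\mu}$, and it is smooth because $\bS$ is smooth.
\end{proof}

We now turn to the formation of singularities from smooth data.

\begin{thm}\label{thm:unsteady}
Let $p\in(1,\infty)$, $\delta>0$ and $\kappa,M>0$.
\begin{itemize}
\item[\rm(i)] There is a $(\kappa,M)$-admissible tensor $\bS$ with the following property. For every bounded domain $\Omega\subset\R^3$ and every $T>0$ there are a force $\bff\in C^\infty(\overline\Omega\times[0,T])$ and a smooth solution of \eqref{eq:ns} on $\overline\Omega\times[0,T)$, vanishing on $\partial\Omega$ and for $t=0$, which blows up at the time $T$.
\item[\rm(ii)] There are a $(\kappa,M)$-admissible tensor $\bS$, a time $T>0$ and a smooth solution of \eqref{eq:ns} with $\bff=\zero$ on $\TT\times[0,T)$ which blows up at the time $T$.
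\end{itemize}
In both cases $\bS$ is smooth and its characteristics depend only on $p$. Blow-up means that the velocity stays bounded while, for some $a,\sigma>0$ and $t\to T$,
$$
\|\Du(t)\|_\infty\sim(T-t)^{-a/\sigma},\qquad\|\Du(t)\|_{3/a}\to\infty.
$$
\end{thm}

\begin{rem}
If $p\ge\frac{11}5$, weak solutions in $L^\infty(L^2)\cap L^p(W^{1,p})$ can be used as test functions. The uniqueness argument in Lemma~\ref{lem:local} then shows that every such solution with the data of Theorem~\ref{thm:unsteady} coincides with ours on $[0,T)$. Thus the global weak solution itself loses its smoothness.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:unsteady}]
Let $\bS$ and $R_0$ be given by Theorem~\ref{thm:law} with $\theta_1=\theta_2=1$, and let $\bPsi,\bu,\pi$ be as in \eqref{eq:u}. We put $\tau=T-t$ and denote by $\cE(\bu,\pi)$ the left-hand side of the first equation in \eqref{eq:ns}. Then $\cE(\bu,\pi)=\zero$ for $t\le T$ and $0<R<R_0$. The solutions constructed below coincide with $\bu$ near the point $(\zero,T)$ and are smooth up to $t=T$ elsewhere. The asserted behaviour as $t\to T$ therefore follows from \eqref{eq:size} and Fatou's lemma.

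For (i), assume that $\zero\in\Omega$. Take the velocity $\curl(\chi(R/\mu)\bPsi)$ and the pressure $\chi(R/\mu)\pi$ with a small $\mu$, and define $\bff$ by the equation. The velocity vanishes near $\partial\Omega$ and near $t=0$. The force vanishes for $R<\mu$, and hence it is smooth up to $t=T$.

To prove (ii), we glue $\bu$ to a smooth solution which is unforced away from the origin, and we absorb the gluing error in the stress tensor. Fix $r_0\in(0,1]$ and $\tau_0>0$ such that $R<R_0$ for $r\le2r_0$ and $0\le\tau\le\tau_0$. There are two further parameters, a small radius $\mu$ and a time $T\le\min\{\tau_0,\mu^\sigma\}$, which will be chosen in this order. We write $F=O_k(\mu^d)$ if $|\nabla^jF|\le C\mu^{d-j}$ for $0\le j\le k$, with $C$ independent of $\mu$ and $T$.

\emph{Step 1: the exterior solution.} Let $\zeta:=\chi(r/r_0)\big(1-\chi(2r/\mu)\big)$, and put $\tilde\bu:=\curl(\zeta\bPsi)$ and $\tilde\pi:=\zeta\pi$. These fields are smooth on $\TT\times[0,T]$, and they equal $\bu$ and $\pi$ for $\mu\le r\le r_0$. Hence
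$$
\cE(\tilde\bu,\tilde\pi)=\bff_0+\bff_1,
$$
where $\bff_0$ is supported in $\{r\le\mu\}$, while $\bff_1$ is supported in $\{r_0\le r\le2r_0\}$ and does not depend on $\mu$. For $T\le T_0(\mu)$, Lemma~\ref{lem:local} provides a smooth solution of
$$
\cE(\tilde\bu+\bv,\tilde\pi+\varpi)=\bff_0,\qquad\divo\bv=0,\qquad\bv(0)=\zero\qquad\text{on }\TT\times[0,T],
$$
which we normalize by $\varpi(\zero,t)=0$. For fixed $\mu$, all derivatives of $\bv$ and $\varpi$ are bounded uniformly in $T$. By uniqueness, $\bv$ and $\varpi$ are equivariant, and in particular $\bv(\zero,t)=\zero$. They satisfy $\partial_t\bv+\nabla\varpi=\cF(\bv)-\bff_1$, where
$$
\cF(\bv):=\divo\big(\bS(\bD\tilde\bu+\bD\bv)-\bS(\bD\tilde\bu)\big)-[\nabla\bv](\tilde\bu+\bv)-[\nabla\tilde\bu]\bv.
$$

We estimate two time derivatives at $t=0$. There $\partial_t\bv+\nabla\varpi=-\bff_1$, so all spatial derivatives of $\partial_t\bv$ and $\nabla\varpi$ are bounded independently of $\mu$ and $T$. Moreover,
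$$
\partial_t^2\bv+\nabla\partial_t\varpi=\cF'(\zero)\,\partial_t\bv-\partial_t\bff_1\qquad\text{at }t=0.
$$
Since $T\le\mu^\sigma$, the homogeneity of $\bPsi$ gives $\nabla\tilde\bu=O_5(\mu^{-a})$. By \eqref{eq:symbol} and the chain rule,
\begin{equation}\label{eq:coeff}
\bS'(\bD\tilde\bu)=O_5(\mu^{-b-5a}).
\end{equation}
Thus $\cF'(\zero)\,\partial_t\bv-\partial_t\bff_1=O_4(\mu^{-1-b-5a})$. By interpolation, the norm of this field in the H\"older space $C^{j,a}(\TT)$ is at most $C\mu^{-1-b-6a-j}$ for $j\le3$. The Helmholtz projection is bounded in these spaces, and therefore
\begin{equation}\label{eq:second}
\partial_t^2\bv=O_3(\mu^{-1-b-6a}),\qquad\nabla\partial_t\varpi=O_3(\mu^{-1-b-6a})\qquad\text{at }t=0.
\end{equation}

\emph{Step 2: gluing.} In $B_{r_0}$ put $\bphi(\bx):=\int_0^1s\,\bv(s\bx)\times\bx\,ds$. Then $\curl\bphi=\bv$ by \eqref{eq:curl}. Define
$$
\bv^*:=\bv-\curl\big(\chi(r/\mu)\bphi\big),\qquad\varpi^*:=\big(1-\chi(r/\mu)\big)\varpi,
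$$
$$
\bu^*:=\curl\big(\chi(r/r_0)\bPsi\big)+\bv^*,\qquad\pi^*:=\chi(r/r_0)\pi+\varpi^*.
$$
The pair $(\bu^*,\pi^*)$ equals $(\bu,\pi)$ for $r\le\mu$, and it equals $(\tilde\bu+\bv,\tilde\pi+\varpi)$ for $r\ge2\mu$. Hence $\bg:=\cE(\bu^*,\pi^*)$ is a smooth equivariant field supported in the shell $\{\mu\le r\le2\mu\}$, where
$$
\bg=\partial_t\bv^*+\nabla\varpi^*-\cF(\bv^*).
$$
Recall that $\bv$ and $\varpi$ vanish at $\bx=\zero$. On the shell and for $t=0$ we therefore have $\bv^*=\zero$, $\partial_t\bv^*=O_5(\mu)$ and $\nabla\varpi^*=O_3(1)$. Furthermore, \eqref{eq:second} holds there for $\bv^*$ and $\varpi^*$. Together with \eqref{eq:coeff}, this gives $\bg=O_3(1)$ and $\partial_t\bg=O_3(\mu^{-1-b-6a})$ at $t=0$.

Let $K\ge2$ be a constant, independent of $\mu$, which is fixed below. Put
$$
\bSig_1:=\cG_0\bg,\qquad\bP_1:=\chi\big(r/(K\mu)\big)\,\bD\bv^*.
$$
By Lemma~\ref{lem:sphere}, the field $\bSig_1$ is supported in the shell, $\divo\bSig_1=\bg$, and
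\begin{equation}\label{eq:small}
\bSig_1=O_1(\mu),\quad\partial_t\bSig_1=O_1(\mu^{-b-6a}),\quad\bP_1=O_1(\mu^\sigma),\quad\partial_t\bP_1=O_1(1)
\end{equation}
at $t=0$. For fixed $\mu$, all derivatives of these fields are bounded uniformly in $T$. So, if $T$ is small enough depending on $\mu$, then \eqref{eq:small} holds on the whole interval $[0,T]$ with twice the constants. We also require that $|\bD\bv|\le1$.

\emph{Step 3: correction of the law.} We regard $\bP_1$ and $\bSig_1$ as functions of $(\bx,\tau)$ and extend them to $\cD$ as follows. First we extend them smoothly to a slightly larger interval of $\tau$, keeping their spatial supports and the bounds \eqref{eq:small} (see \cite{See}). Then we compose, in the variable $\tau$, with a smooth $1$-Lipschitz map of $\R$ into this interval which is the identity on $[0,T]$. Finally we multiply by $\chi(\tau/\mu^\sigma)$. On the supports of the resulting fields we have $R\sim\mu$. More precisely, $\bSig_1=\zero$ for $R\ge C_1\mu$, where $C_1\ge1$ depends neither on $K$ nor on $\mu$. We now fix $K:=8^{1/a}C_1$. From \eqref{eq:small} we obtain
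$$
\|\bP_1\|_{1;-a}\le C\mu^{a+\sigma},\qquad\|\bSig_1\|_{1;-b}\le C\big(\mu^{1+b}+\mu^{\sigma-6a}\big).
$$
Both quantities tend to zero with $\mu$, because $6a<\sigma$. For small $\mu$, Lemma~\ref{lem:correct} with $R_1=C_1\mu$ thus yields a map $\widehat\bS$ such that $\bS+\widehat\bS$ is admissible, with the characteristics $\frac12\gamma_0$ and $2\gamma_1$.

We claim that $\widehat\bS(\Du^*)=\bSig_1$ on all of $\TT\times[0,T)$, provided that $\mu$ is small. For $r\le K\mu$ we have $\Du^*=\Du+\bP_1$, and the claim is Lemma~\ref{lem:correct}(i). For $r\ge K\mu$, estimate \eqref{eq:size} gives
$$
|\Du^*|\le2(K\mu)^{-a}+C=\tfrac14(C_1\mu)^{-a}+C\le\tfrac12R_1^{-a},
$$
so that $\widehat\bS(\Du^*)=\zero=\bSig_1$ by Lemma~\ref{lem:correct}(ii). Consequently,
$$
\partial_t\bu^*+[\nabla\bu^*]\bu^*-\divo(\bS+\widehat\bS)(\Du^*)+\nabla\pi^*=\bg-\divo\bSig_1=\zero
$$
in $\TT\times[0,T)$. The field $\bu^*$ is solenoidal and smooth there, and it coincides with $\bu$ for $r\le\mu$. This proves (ii).
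\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{BR} L.~C. Berselli, M. R\r u\v zi\v cka, Global regularity properties of steady shear thinning flows, J. Math. Anal. Appl. 450 (2017), 839--871.
\bibitem{DLS} C. De Lellis, L. Sz\'ekelyhidi, Dissipative continuous Euler flows, Invent. Math. 193 (2013), 377--407.
\bibitem{DK} L. Diening, P. Kaplick\'y, $L^q$ theory for a generalized Stokes system, Manuscripta Math. 141 (2013), 333--361.
\bibitem{DKS} L. Diening, P. Kaplick\'y, S. Schwarzacher, Campanato estimates for the generalized Stokes system, Ann. Mat. Pura Appl. 193 (2014), 1779--1794.
\bibitem{FS} M. Fuchs, G. Seregin, Variational Methods for Problems from Plasticity Theory and for Generalized Newtonian Fluids, Lecture Notes in Math. 1749, Springer, 2000.
\bibitem{ISSV} F. Iandoli, B. Sciunzi, G. Spadaro, D. Vuono, Sobolev regularity and Calder\'on--Zygmund estimates for the symmetric $p$-Laplace system, arXiv:2612.30326.
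\bibitem{KMS97} P. Kaplick\'y, J. M\'alek, J. Star\'a, Full regularity of weak solutions to a class of nonlinear fluids in two dimensions -- stationary, periodic problem, Comment. Math. Univ. Carolin. 38 (1997), 681--695.
\bibitem{KMS02} P. Kaplick\'y, J. M\'alek, J. Star\'a, Global-in-time H\"older continuity of the velocity gradients for fluids with shear-dependent viscosities, NoDEA 9 (2002), 175--195.
\bibitem{KR} M. K\v repela, M. R\r u\v zi\v cka, Solenoidal difference quotients and their application to the regularity theory of the $p$-Stokes system, Calc. Var. Partial Differential Equations 59 (2020).
\bibitem{Lad} O.~A. Ladyzhenskaya, New equations for the description of the motions of viscous incompressible fluids, and global solvability for their boundary value problems, Trudy Mat. Inst. Steklov. 102 (1967), 85--104.
\bibitem{LR} Z. Lei, X. Ren, A simplified proof of finite-time blowup of Navier--Stokes with smooth forcing, arXiv:2611.41379.
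\bibitem{MNRR} J. M\'alek, J. Ne\v cas, M. Rokyta, M. R\r u\v zi\v cka, Weak and Measure-valued Solutions to Evolutionary PDEs, Chapman \& Hall, 1996.
\bibitem{Min} G.~J. Minty, Monotone (nonlinear) operators in Hilbert space, Duke Math. J. 29 (1962), 341--346.
\bibitem{Moo} C. Mooney, Finite time blowup for parabolic systems in two dimensions, Arch. Ration. Mech. Anal. 223 (2017), 1039--1055.
\bibitem{MS} C. Mooney, O. Savin, Some singular minimizers in low dimensions in the calculus of variations, Arch. Ration. Mech. Anal. 221 (2016), 1--22.
\bibitem{Nec} J. Ne\v cas, Example of an irregular solution to a nonlinear elliptic system with analytic coefficients and conditions for regularity, in: Theory of Nonlinear Operators, Akademie-Verlag, Berlin, 1977, 197--206.
\bibitem{See} R.~T. Seeley, Extension of $C^\infty$ functions defined in a half space, Proc. Amer. Math. Soc. 15 (1964), 625--626.
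\bibitem{Ser} G.~A. Seregin, Partial regularity for solutions to the modified Navier--Stokes equations, J. Math. Sci. (New York) 109 (2002), 1984--1996.
\bibitem{Shi} T.~N. Shilkin, Full internal regularity for solutions of the two-dimensional modified Navier--Stokes system, St. Petersburg Math. J. 13 (2002), 123--148.
\bibitem{SJ} J. Star\'a, O. John, Some (new) counterexamples of parabolic systems, Comment. Math. Univ. Carolin. 36 (1995), 503--510.
\bibitem{SY} V. \v Sver\'ak, X. Yan, Non-Lipschitz minimizers of smooth uniformly convex functionals, Proc. Natl. Acad. Sci. USA 99 (2002), 15269--15276.
\bibitem{Relax} Where Navier--Stokes singularities live, and a minimal relaxation-time correction that removes them, preprint, arXiv:2612.08050.
\end{thebibliography}

\end{document}
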